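\documentclass[leqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{mainrem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\bH}{\overline{\mathcal H}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\St}{\mathrm{St}}
\newcommand{\BS}{\mathrm{BS}}\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
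\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TSym}{TSym}

\title{An algebraic construction of the cohomology of $\GL_n$\\
with applications to Bianchi cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, over a number field containing a CM field, the whole cohomology of a congruence subgroup of $\GL_n$ in characteristic zero comes from the equivariant coherent cohomology of a CM abelian scheme. This holds in every degree and for all algebraic coefficients, and it includes the cuspidal classes. We refine the Eisenstein--Kronecker class of a matrix algebra to an integral map from Steinberg homology to cohomology, and identify this map with Borel--Serre duality multiplied by an operator-valued $L$-value. It follows that the top cohomology is spanned by $n$-fold products of Eisenstein--Kronecker classes. In particular, the degree-two class of every Bianchi cusp form is a sum of products of two Eisenstein classes of a smaller congruence subgroup.
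\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $L$ be a totally imaginary number field, $\Gamma\subset\GL_n(L)$ a torsion-free congruence subgroup with $n\geq2$, and $V$ an algebraic representation. The groups
\[
H^i(\Gamma,V)=H^i(Y_\Gamma,V)
\]
are described by automorphic forms. The locally symmetric space $Y_\Gamma$ is not Hermitian, so no Shimura variety lies behind them.

When $L$ contains a CM field, some classes nevertheless come from algebraic geometry. The group $\Gamma$ acts on a power of a CM abelian variety, and Kings and Sprang \cite{KS} attach Eisenstein--Kronecker classes to such an action. Du \cite{Du} computed these classes for noncommutative $\Gamma$ and so constructed Eisenstein cohomology of Bianchi groups algebraically. The classes obtained in this way are very special: they lie in one degree, and they are induced from characters of a parabolic subgroup of type $(1,n-1)$. We ask how much of the remaining cohomology has a similar origin. In characteristic zero, all of it does.

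\subsection*{Main results}

Let $L$ contain a CM field. Write $\cO$ for its ring of integers and $d_L$ for its discriminant, and put
\[
[L:\Q]=2d,\qquad N=dn^2,\qquad \nu=N-n .
\]
Let $\Gamma=\Gamma(M)\subset\GL_n(\cO)$ be the principal congruence subgroup of level $M\geq3$. Its cohomological dimension is $\nu$. Let $\cA_0$ be an abelian scheme with complex multiplication by $\cO$, of type $\Sigma$, over $R=\cO_F[1/Md_L]$, where $F$ is a large enough number field. Let $V$ be an irreducible algebraic representation, with the $R$-structure and the normalization of Section~\ref{ss:coeff}. If $\St$ is the Steinberg module of $\GL_n(L)$, Borel--Serre duality is an isomorphism
\[
\BS\colon H_j(\Gamma,\St\otimes V)\xrightarrow{\ \sim\ }H^{\nu-j}(\Gamma,V)
\]
defined by intersection theory on $Y_\Gamma$.

Call an integer $k\geq0$ \emph{admissible} if $k+n$ is divisible by a certain integer $w$, which depends only on $(L,\Sigma)$. For admissible $k$ we define a Hecke character $\Psi_k$, of infinity type $-(k+n)\Sigma$, on the ideals $\mathfrak t=(t)$ with $t\in1+M\cO$. We then form the series of Hecke operators
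\[
\mathbf L_k=\sum_{\mathfrak t}\Psi_k(\mathfrak t)\,T(\mathfrak t).
\]
It is a partial standard $L$-value with values in the endomorphisms of cohomology.

\begin{mainthm}[Algebraic form of Borel--Serre duality; see Definition~\ref{def:EK} and Theorem~\ref{thm:formula}]\label{A}
For each admissible $k$, the $\Gamma\times\Gamma$-equivariant coherent cohomology of $M_n(\cO)\otimes_\cO\cA_0$ defines $R$-linear maps
\[
EK_k\colon H_j(\Gamma,\St\otimes V)\longrightarrow H^{\nu-j}(\Gamma,V),\qquad 0\leq j\leq\nu .
\]
If $k$ exceeds an explicit bound $k_0$, then $\mathbf L_k$ converges, and over $\C$
\[
EK_k=\pm\,\mathsf C_k\cdot\mathbf L_k\circ\BS .
\]
The nonzero constant $\mathsf C_k$ is an explicit product of factorials, CM periods, and powers of $M$ and $2\pi i$.
\end{mainthm}

\begin{maincor}[All classes are algebraic]\label{B}
For all sufficiently large admissible $k$, the map $EK_k\otimes F$ is an isomorphism in every degree. The cokernel of $EK_k$ in $H^i(\Gamma,V)/\mathrm{torsion}$ is then finite, and its Fitting ideal is generated by $\det\bigl(\mathsf C_k\mathbf L_k\mid H^i(\Gamma,V_\C)\bigr)$.
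\end{maincor}

Every congruence subgroup contains some $\Gamma(M)$, and corestriction is surjective in characteristic zero. The construction therefore reaches the cuspidal, residual and Eisenstein cohomology of all congruence subgroups.

In degree $\nu$ the result can be stated without the Steinberg module. By the \emph{Eisenstein--Kronecker classes of $\GL_n$} we mean the classes of degree $dn-1$ attached to $\cA_0^n$ in Definition~\ref{def:abs}.

\begin{mainthm}[Generation by products]\label{C}
Let $\Gamma_0\subset\GL_n(L)$ be a congruence subgroup and $V$ an algebraic representation over $\overline\Q$. Every class in $H^\nu(\Gamma_0,V)$ becomes, on some principal congruence subgroup $\Gamma'$, a finite sum of classes
\[
\pi(\xi_1\cup\dots\cup\xi_n).
\]
Here the $\xi_i\in H^{dn-1}(\Gamma',W_i)$ are Eisenstein--Kronecker classes of $\GL_n$, and $\pi\colon W_1\otimes\dots\otimes W_n\to V$ is a $\Gamma'$-equivariant map over $\overline\Q$.
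\end{mainthm}

For Bianchi groups $d=1$ and $n=\nu=2$. So every class in $H^2$, and in particular the class of every cusp form, is a sum of products of two Eisenstein classes of degree one on a smaller congruence subgroup.

\begin{mainrem}[Scope of the results]
The source and the target of $EK_k$ are isomorphic by the theorem of Borel and Serre. What is new is that a map defined on an abelian scheme, without the symmetric space, is such an isomorphism. The map $EK_k$ is also defined on torsion classes, but we do not prove that it reaches all of them. Nor do we compute it for $k\leq k_0$.
\end{mainrem}

Eisenstein cocycles for Bianchi groups were introduced by Sczech \cite{Sc}. Bergeron, Charollois and Garc\'ia \cite{BCG} treated $\GL_n$ over imaginary quadratic fields, and for $d=1$ the forms in Proposition~\ref{prop:rankone} are essentially theirs. Section~\ref{ss:abs} is a variant of the construction in \cite{KS}, and our complex realization follows the Dolbeault model of \cite{KS,Du}. Arrangements of subgroups are used to build Eisenstein cocycles in \cite{SV,LSSW}. Liu \cite{Liu} pairs Eisenstein--Kronecker classes with given automorphic classes to construct $p$-adic Rankin--Selberg $L$-functions.

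Theorem~\ref{C} is an analogue of the results of Borisov and Gunnells \cite{BG} on products of classical Eisenstein series. For $n=2$, the pairing of such a product with a cusp form is a Rankin--Selberg integral of the kind studied by Hida \cite{Hi}. Our proof uses no automorphic representations and no nonvanishing theorem for $L$-functions. The idea of a kernel on the space of matrices is that of Godement and Jacquet \cite{GJ}. The idea of generating cohomology from a formula for the diagonal is familiar from moduli of sheaves \cite{Be}.

\subsection*{Overview of the approach}

We cover the complement of the origin in $M_n(\cO)\otimes\cA_0$ by the open sets ``$Zv\neq0$'', for nonzero $v\in L^n$. After a twist by a torsion line bundle, an intersection of these sets has no cohomology unless its vectors span $L^n$. The \v Cech complex is therefore indexed by the Lee--Szczarba resolution of $\St$. Evaluation at the torsion point $M^{-1}\cdot1$, which lies in all the open sets, gives $EK_k$.

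Over $\C$, the map $EK_k$ is given by a kernel on $Y_\Gamma\times Y_\Gamma$. This kernel is a sum of Cauchy--Fantappi\`e forms indexed by the integral matrices congruent to $1$ modulo $M$. The matrices in $\Gamma$ contribute a map which, up to a scalar, does not depend on $k$. As $k\to\infty$ their kernel concentrates on the diagonal, so that map is a multiple of $\BS$. The other matrices contribute its Hecke translates.

\subsection*{Outline of the paper}

Section~1 fixes the abelian schemes, flat bundles and coefficients. Section~2 constructs $EK_k$. Section~3 computes its complex realization and the diagonal term. Section~4 proves the main results.

\section{CM abelian schemes and coefficient systems}

We first collect the objects on which the construction takes place.

\subsection{Algebraic bases and periods}

Fix a set $\Sigma$ of $d$ complex embeddings of $L$ lifted from a CM type of a CM subfield, and identify $L\otimes\R$ with $\C^\Sigma$. For $t\in L$ put $t^\Sigma=\prod_{\tau\in\Sigma}\tau(t)$, so that $|t^\Sigma|^2=N_{L/\Q}(t)$. If $u$ is a unit, every conjugate of $u^\Sigma$ equals $u^{\Sigma'}$ for another lifted CM type $\Sigma'$. Hence $u^\Sigma$ is a root of unity. Let $w\geq1$ be an integer with $(u^\Sigma)^w=1$ for all $u\in\cO^\times$.

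The torus $\C^\Sigma/\cO$ is isogenous to a power of a CM abelian variety. It is therefore defined over a number field, with potentially good reduction everywhere. Given $M\geq3$, choose a number field $F\subset\C$ containing $\mu_M$ and the conjugates of $L$, and put $R=\cO_F[1/Md_L]$. We take $F$ so large that:
\begin{itemize}
\item the torus has a model $\cA_0/R$ with $\cO$-action, and $\cA_0[M^2]$ is constant;
\item the eigenspaces of $\cO$ on $\Lie\cA_0$ and on $\mathcal H_0=H^1_{\rm dR}(\cA_0/R)^\vee$ are free.
\end{itemize}
For $\tau\in\Sigma$, let $\partial_\tau$ generate the $\tau$-eigenspace of $\Lie\cA_0$, and let $e_\tau$ generate the $\bar\tau$-eigenspace of $\mathcal H_0$. Put $\bH_0=\bigoplus_\tau Re_\tau$. The periods $\Omega_\tau,\eta_\tau\in\C^\times$ are defined by
\[
\partial_\tau=\Omega_\tau^{-1}\,\partial/\partial z_\tau
\]
and by the requirement that $1\in\cO=H_1(\cA_0(\C),\Z)$ project to $\sum_\tau\eta_\tau e_\tau$ in $\bH_0\otimes\C$.

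Let $\Lambda$ be a free $\cO$-module of finite rank. Put $\cA=\Lambda\otimes_\cO\cA_0$ and $\bH=\Lambda\otimes_\cO\bH_0$. Let $\ell$ be the relative dimension of $\cA$, and $\omega^\ell$ the module of invariant $\ell$-forms. Then $\cA(\C)=\Lambda_\R/\Lambda$, where $\Lambda_\R=\Lambda\otimes_\Z\R$ has the complex structure given by $\Sigma$. The map $\Lambda\to\bH_\C$ extends $\R$-linearly to
\[
\Lambda_\R\longrightarrow\bH_\C,\qquad Z\longmapsto[Z]=\sum_\tau\eta_\tau\overline{Z_\tau}\,e_\tau .
\]

\subsection{Flat bundles and moment maps}

\begin{defn}
A \emph{datum} $(x,\chi,G)$ of level $M$ consists of a point $x\in M^{-1}\Lambda\smallsetminus\Lambda$, a nontrivial character $\chi$ of $\Lambda/M\Lambda$, and a group $G$ acting $\cO$-linearly on $\Lambda$. We require that $G$ act trivially on $\Lambda/M\Lambda$ and that $\chi(gx-x)=1$ for all $g\in G$.
\end{defn}

The character $\chi$ cuts out a flat line bundle $\mathcal P_\chi\subset[M]_*\cO_\cA$. Its sections over $\C$ are the functions on $\Lambda_\R$ with $f(z+\lambda)=\chi(\lambda)^{-1}f(z)$. Evaluation at the point $x/M\in\cA(R)$ trivializes $x^*\mathcal P_\chi$ equivariantly.

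The projection $H^1_{\rm dR}(\cA/R)^\vee\to\bH$ is an element of $H^1_{\rm dR}(\cA/R)\otimes\bH$. It defines an extension of flat bundles
\[
0\longrightarrow\bH\otimes\cO_\cA\longrightarrow\mathcal L\longrightarrow\cO_\cA\longrightarrow0 .
\]
We fix a splitting at the origin. The extension then has no nontrivial automorphisms, so it is $G$-equivariant. For the same reason there is a unique isomorphism $\mathcal L\to[M]^*\mathcal L$ which respects the splittings and induces $M$ on $\bH$ and the identity on $\cO_\cA$. It transports the splitting from $0$ to $x$, and so gives a projection $x^*\mathcal L\to\bH$.

For $q\geq0$ put
\[
\cE=\mathcal P_\chi\otimes\TSym^q\mathcal L,\qquad\cF=\cE\otimes\Omega^\ell_{\cA/R},
\]
where $\TSym$ denotes symmetric tensors. The two trivializations give an equivariant moment map $\operatorname{mom}_x\colon x^*\cE\to\TSym^q\bH$.

Over $\C$, and for the appropriate sign of the extension class, sections of $\cE$ are functions on $\Lambda_\R$ with values in $\TSym^q(\C\oplus\bH_\C)$ such that
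\[
f(z+\lambda)=\chi(\lambda)^{-1}u_\lambda^{-1}f(z),\qquad u_\lambda(t,v)=(t,v+t[\lambda]).
\]
The connection is $d$, and the projection at $x$ is $(t,v)\mapsto v+t[x]$. Hence the constant functions $\varepsilon_\lambda=(1,[\lambda])^{\otimes q}$ satisfy
\begin{equation}\label{eq:mom}
\operatorname{mom}_x(\varepsilon_\lambda)=[x+\lambda]^{\otimes q}.
\end{equation}

\begin{lem}\label{lem:vanish}
Let $\Lambda'\subset\Lambda$ be a saturated $\cO$-submodule on which $\chi$ is nontrivial. Let $U\subset\cA$ be the preimage of an open subset of $(\Lambda/\Lambda')\otimes\cA_0$. Then $\RG(U,\cF)=0$ and $\RG(U(\C),\cF^{\rm an})=0$.
\end{lem}

\begin{proof}
The bundle $\cF$ is an iterated extension of copies of $\mathcal P_\chi$. Each geometric fiber of $\cA\to(\Lambda/\Lambda')\otimes\cA_0$ is a translate of $\Lambda'\otimes\cA_0$. On it, $\mathcal P_\chi$ belongs to a nontrivial character of the connected \'etale covering $[M]$. So it is a nontrivial element of $\mathrm{Pic}^0$, and it has no cohomology \cite[\S8]{Mu}. By cohomology and base change, all direct images of $\cF$ vanish. The morphism is proper, so the analytic direct images vanish too.
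\end{proof}

\subsection{Coefficient systems}\label{ss:coeff}

We regard a matrix over $L$ as the tuple of its images under $\Sigma$. For a tuple $s=(s_\tau)$ of $n\times n$ matrices, put
\[
D(s)=\prod_\tau\det s_\tau,\qquad\Tr s=\sum_\tau\tr s_\tau .
\]
For $\tau\in\Sigma$, let $\rho_\tau$ and $\rho'_\tau$ be polynomial representations of $\GL_n$ on free $\Z$-modules, irreducible over $\C$, of degrees $a_\tau$ and $b_\tau$. Let $\mu_{\tau,1}\geq\dots\geq\mu_{\tau,n}$ be the highest weight of $\rho_\tau$. Put
\[
\rho=\bigotimes_\tau\rho_\tau,\quad\rho'=\bigotimes_\tau\rho'_\tau,\quad a=\sum_\tau a_\tau,\quad b=\sum_\tau b_\tau,\quad k_0=3N+dna+b .
\]
The coefficient module is $V=V_\rho\otimes V_{\rho'}\otimes R$, on which $\gamma$ acts by $\rho({}^t\gamma^{-1})\otimes\rho'(\bar\gamma)$.

Every irreducible algebraic representation of $\operatorname{Res}_{L/\Q}\GL_n$ takes this form after a twist by $(\overline D/D)^m$ with $m$ large. If $w\mid m$, the twist is trivial on $\GL_n(\cO)$. So no generality is lost.

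\section{Algebraic construction of the duality map}

We define Eisenstein--Kronecker classes for an arbitrary datum, and then refine the class of the matrix algebra. Everything in this section is defined over $R$.

\subsection{Eisenstein--Kronecker classes}\label{ss:abs}

The local cohomology of $\cF$ along the zero section is concentrated in degree $\ell$. By Lemma~\ref{lem:vanish} we have $\RG(\cA,\cF)=0$. Hence
\begin{equation}\label{eq:loc}
\RG(\cA\smallsetminus0,\cF)\cong H^\ell_0(\cA,\cF)[1-\ell]
\end{equation}
in the derived category of $R[G]$-modules. The same holds analytically.

The splitting at the origin gives an invariant element $\varepsilon_0$ of $0^*\cE=\operatorname{Ext}^\ell(\cO_0,\cF)$. Let $\delta_0\in H_0^\ell(\cA,\cF)$ be its image. In local coordinates, $\delta_0$ is the class of $\varepsilon_0\,dZ/(Z_1\cdots Z_\ell)$, where $dZ=dZ_1\wedge\dots\wedge dZ_\ell$. The invariant vector fields act on $\cF$ through the connection, and these actions commute. So $P\mapsto P(\nabla)\delta_0$ and \eqref{eq:loc} give a morphism
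\begin{equation}\label{eq:res}
\Sym^p(\Lie\cA)[1-\ell]\longrightarrow\RG(\cA\smallsetminus0,\cF).
\end{equation}

\begin{defn}\label{def:abs}
Put $W^{p,q}=\Hom(\Sym^p\Lie\cA,\TSym^q\bH\otimes\omega^\ell)$. The \emph{Eisenstein--Kronecker class}
\[
EK^{p,q}(x,\chi)\in H^{\ell-1}(G,W^{p,q})
\]
is the composite of \eqref{eq:res}, pullback to $x$, and $\operatorname{mom}_x$. For $\Lambda=\cO^n$, and data of any level with $G$ a congruence subgroup, these are the \emph{Eisenstein--Kronecker classes of $\GL_n$}.
\end{defn}

The character $\chi$ plays the role of the trace-zero function in \cite{KS,Du}.

\subsection{The Steinberg refinement for the matrix algebra}

Now let $\Lambda=M_n(\cO)$, so that $\ell=N$. Let $G=\Gamma\times\Gamma$ act by $Z\mapsto\gamma_1Z\gamma_2^{-1}$.

The units $u\equiv1\pmod M$ form a free abelian group of rank $d-1$. So the homomorphism $u\mapsto(u-1)/M$ from this group to $\cO/M\cO\cong(\Z/M)^{2d}$ is not surjective. Fix a nontrivial character $\psi$ of $\cO/M\cO$ which is trivial on its image, and put
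\[
x=M^{-1}\cdot1,\qquad\chi(\lambda)=\psi(\tr\lambda).
\]
Since $\det(1+M\lambda)\equiv1+M\tr\lambda\pmod{M^2}$, we have
\begin{equation}\label{eq:chi}
\chi(\lambda)=\psi\bigl((\det(1+M\lambda)-1)/M\bigr).
\end{equation}
Taking $1+M\lambda=\gamma_1\gamma_2^{-1}$ shows that $(x,\chi,G)$ is a datum. We use it with $q=b$.

For nonzero $v\in L^n$ put
\[
\Lambda_v=\{Z\in\Lambda\mid Zv=0\},\qquad U_v=\cA\smallsetminus(\Lambda_v\otimes\cA_0).
\]
These open sets cover $\cA\smallsetminus0$, and $(\gamma_1,\gamma_2)U_v=U_{\gamma_2v}$. For a tuple $\sigma=(v_0,\dots,v_r)$ of nonzero vectors, put $U_\sigma=\bigcap_iU_{v_i}$. Call $\sigma$ \emph{degenerate} if its vectors do not span $L^n$.

\begin{lem}\label{lem:cover}
The section $x$ factors through every $U_v$. If $\sigma$ is degenerate, then $\cF$ has no cohomology on $U_\sigma$, either algebraically or analytically.
\end{lem}

\begin{proof}
The matrices in $1+M\Lambda$ have nonzero determinant, so $1\notin M\Lambda+\Lambda_v$. The image of $x$ in $(\Lambda/\Lambda_v)\otimes\cA_0$ is therefore a nonzero $M$-torsion section. As $M\in R^\times$, it is nonzero in every fiber.

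If $\sigma$ is degenerate, its span meets $\cO^n$ in a proper direct summand. Hence $\Lambda'=\bigcap_i\Lambda_{v_i}$ contains an idempotent of rank one. So $\tr\Lambda'=\cO$, and $\chi$ is nontrivial on $\Lambda'$. Now Lemma~\ref{lem:vanish} applies to $U_\sigma$.
\end{proof}

Let $C_r$ be the free abelian group on the $(r+1)$-tuples of nonzero vectors, with the simplicial boundary. Let $S_\bullet$ be the quotient of $C_\bullet$ by the degenerate tuples. This is a complex of free $\Z[\Gamma]$-modules which vanishes below degree $n-1$. Its only homology is $\St$, in degree $n-1$ \cite[Theorem~3.1]{LS}. Thus
\[
H_j(\Gamma,\St\otimes V)=H_{j+n-1}(S_\bullet\otimes_\Gamma V).
\]

Let $\check C$ be the total \v Cech complex of the covering $(U_v)$, with values in the Godement resolution of $\cF$. It is a complex of $G$-modules computing $\RG(\cA\smallsetminus0,\cF)$. Let $\check C_0\subset\check C$ consist of the cochains that vanish on degenerate tuples. By Lemma~\ref{lem:cover}, the inclusion is a quasi-isomorphism, and all components of a cochain can be pulled back to $x$. Since $\operatorname{Spec}R$ is affine, we obtain a morphism
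\begin{equation}\label{eq:refine}
\RG(\cA\smallsetminus0,\cF)\cong\check C_0\longrightarrow\Hom(S_\bullet,x^*\cF)\longrightarrow\Hom(S_\bullet,\TSym^b\bH\otimes\omega^N)
\end{equation}
in the derived category of $R[G]$-modules.

The bases $\partial_\tau$ and $e_\tau$ identify $\Lie\cA$ and $\bH$ with $M_n(R)^\Sigma$, and they trivialize $\omega^N$. Through the pairing $\la s,Z\ra=\Tr(sZ)$, an element of $\Sym\Lie\cA$ is a polynomial in a tuple of matrices $s$. The group $G$ acts on such tuples by $s\mapsto\gamma_2s\gamma_1^{-1}$. Put
\[
P_k(s)=D(s)^k\rho({}^ts).
\]
This is an $\End V_\rho$-valued polynomial of degree $a+dnk$. The polynomial map $\rho'$ defines a linear map $\TSym^b\bH\to\End V_{\rho'}\otimes R$ with $Z^{\otimes b}\mapsto\rho'(Z)$.

Apply \eqref{eq:res} and \eqref{eq:refine} to the entries of $P_k$, then apply $\rho'$, and trivialize $\omega^N$. This operation is $G$-equivariant up to the $(k+n)$-th power of the character $D(\gamma_2\gamma_1^{-1})$, which is trivial when $w\mid k+n$. For admissible $k$ we thus get a class in
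\[
H^{N-1}\bigl(\Gamma\times\Gamma,\Hom(S_\bullet\otimes V,V)\bigr)=H^{N-1}\bigl(\Gamma,\Hom(S_\bullet\otimes_\Gamma V,V)\bigr).
\]
Here the second factor of $G$ acts on $S_\bullet\otimes V$, and the first acts on the target.

\begin{defn}\label{def:EK}
The map $EK_k\colon H_j(\Gamma,\St\otimes V)\to H^{\nu-j}(\Gamma,V)$ is evaluation of this class on cycles in $S_{j+n-1}\otimes_\Gamma V$.
\end{defn}

\section{Analytic realization of the duality map}

In this section all coefficients are complex. We represent $EK_k$ by a convergent series of differential forms and compute its main term. A sign $\pm$ may depend on the degrees, but not on the class to which a formula is applied.

Let $\mathcal C$ be the cone of positive definite Hermitian elements of $M_n(\C)^\Sigma$, with the action $g\cdot h=ghg^*$. Put $X=\mathcal C/\R_{>0}$, which we identify with $\{h\in\mathcal C\mid\Tr h=1\}$. Then $Y_\Gamma=\Gamma\backslash X$ is an oriented manifold of dimension $N-1$.

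\subsection{Cauchy--Fantappi\`e forms}

Consider an arbitrary datum. Let $Z_i$ be linear coordinates on $\Lambda_\R$, and let $s_i$ be the dual coordinates. Put
\[
\varpi(s)=\sum_i(-1)^{i-1}s_i\,ds_1\wedge\cdots\widehat{ds_i}\cdots\wedge ds_\ell .
\]
For a homogeneous polynomial $P(s)$ of degree $p$, define
\[
\beta_P(Z,s)=(\ell+p-1)!\,\frac{P(s)\,\varpi(s)}{\la s,Z\ra^{\ell+p}} .
\]
For fixed $Z$, this is a holomorphic form of top degree on an open subset of the projective space of the $s$. Hence $\beta_P\wedge dZ$ is closed. It is unchanged when $\GL_\C(\Lambda_\R)$ acts simultaneously on $P$, $Z$ and $s$. Where $\la s,Z\ra$ is positive, Euler's integral expresses $\beta_P$ as a fiber integral:
\begin{equation}\label{eq:laplace}
\beta_P(Z,s)=\int_{t\in\R_{>0}}P(ts)\,e^{-\la ts,Z\ra}\,d(ts_1)\wedge\dots\wedge d(ts_\ell).
\end{equation}

\begin{lem}\label{lem:BM}
Let $Z\mapsto s(Z)$ be antilinear, with $\la s(Z),Z\ra$ a positive definite Hermitian form. If $p-q>\ell$, then
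\begin{equation}\label{eq:K}
K_P=\sum_{\lambda\in\Lambda}\chi(\lambda)\,\varepsilon_\lambda\,\beta_P\bigl(z+\lambda,s(z+\lambda)\bigr)\wedge dZ
\end{equation}
is a smooth closed $\cE$-valued form on $\cA(\C)\smallsetminus0$. Its Dolbeault class corresponds to $\pm P(\nabla)\delta_0$ under \eqref{eq:loc}.
\end{lem}

\begin{proof}
The terms and their derivatives are $O(|\lambda|^{q-p-\ell})$, locally uniformly, and $\Lambda$ has rank $2\ell$ over $\Z$. So the series converges. Reindexing shows that it has the transformation law of $\cE$.

The image of its class in local cohomology can be computed near the origin. There the terms with $\lambda\neq0$ sum to a smooth closed form, which contributes nothing. The form $\beta_1(z,s(z))\wedge dZ$ is the Bochner--Martinelli form. It corresponds to the \v Cech cocycle $\pm dZ/(z_1\cdots z_\ell)$; see \cite{Ha}. To check the normalization, take orthonormal coordinates, put $s_i=t_i\bar z_i$, and integrate over the simplex of the $t_i$ using \eqref{eq:laplace}. Finally, $s(z)$ is antiholomorphic, so $P(\partial/\partial z)\beta_1=(-1)^p\beta_P$.
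\end{proof}

For $U\subset\cA$ open, let $\mathfrak A(U)$ be the complex of smooth $\cE$-valued forms on $U(\C)\times X$ that are divisible by $dZ$, with degrees lowered by $\ell$. By the Dolbeault and Poincar\'e lemmas, it computes $\RG(U(\C),\cF^{\rm an})$. This identification is compatible with restriction, with group actions and with pullback to $x$. We use the following consequence of \eqref{eq:loc}:
\begin{quote}
$(*)$ If $W$ is a $G$-module, a morphism $W[1-\ell]\to\RG(\cA(\C)\smallsetminus0,\cF^{\rm an})$ in the derived category of $G$-modules is determined by the map it induces on $H^{\ell-1}$.
\end{quote}

For $\Lambda=\cO^n$ and nonzero $z\in\Lambda_\R$, let $\mathsf e^{p,q}(z)$ be the $W^{p,q}$-valued form on $X$ given by
\[
P\longmapsto\beta_P(z,z^*h^{-1})\otimes[z]^{\otimes q}\otimes dZ .
\]

\begin{prop}\label{prop:rankone}
Let $\Lambda=\cO^n$ and $p-q>dn$. Then $\pm EK^{p,q}(x,\chi)$ is represented by
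\[
\Eis^{p,q}(x,\chi)=\sum_{\lambda\in\cO^n}\chi(\lambda)\,\mathsf e^{p,q}(x+\lambda).
\]
\end{prop}

\begin{proof}
In \eqref{eq:K} take $s(Z)=Z^*h^{-1}$, and let $h\in X$ vary. The same estimate applies, and $P\mapsto K_P$ is an equivariant map to the cocycles of $\mathfrak A(\cA\smallsetminus0)$. By Lemma~\ref{lem:BM} and $(*)$, it represents \eqref{eq:res} up to sign. Now pull back to $x$ and use \eqref{eq:mom}.
\end{proof}

\subsection{The kernel on the matrix algebra}

Return to $\Lambda=M_n(\cO)$. To a tuple $\sigma=(v_0,\dots,v_r)$ we attach the simplex of positive semidefinite matrices
\[
h_\sigma(t)=\sum_it_iv_iv_i^*,\qquad t\in\Delta^r .
\]
The matrix $h_\sigma(t)$ is definite exactly when the $v_i$ with $t_i>0$ span $L^n$. For invertible $Z$, define an $\End V$-valued form in the variables $(h_1,h_2)$ by
\[
B_k(Z)=\beta_{P_k}(Z,h_2Z^*h_1^{-1})\otimes\rho'(\overline Z).
\]
It is defined for $h_1\in X$ and all nonzero semidefinite $h_2$. For a chain $c=\sum\sigma\otimes u_\sigma$ and such a form $B$, we write
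\[
\int_cB=\sum_\sigma\int_{h_2\in h_\sigma}B\,u_\sigma .
\]
This is a $V$-valued form in the variable $h_1\in X$.

\begin{thm}\label{thm:real}
Let $k>k_0$ be admissible, and let $c\in S_r\otimes V$ represent a cycle of $S_\bullet\otimes_\Gamma V$. Then $EK_k(c)$ is represented by the $\Gamma$-invariant closed form
\[
\pm\prod_{\tau\in\Sigma}\frac{\eta_\tau^{b_\tau}}{\Omega_\tau^{a_\tau+nk+n^2}}\cdot\sum_{\lambda\in\Lambda}\chi(\lambda)\int_cB_k(x+\lambda).
\]
The series converges absolutely and locally uniformly on $X$.
\end{thm}

\begin{proof}
The entries of $P_k$ span a $G$-module $W$. For $P\in W$ and a tuple $\sigma$, put
\[
K_{P,\sigma}=\sum_{\lambda}\chi(\lambda)\,\varepsilon_\lambda\int_{\Delta^r}\beta_P\bigl(Z,h_\sigma(t)Z^*h_1^{-1}\bigr)\wedge dZ,\qquad Z=z+\lambda .
\]

\emph{Convergence.} Let $(z,h_1)$ stay in a compact set lying over $U_\sigma(\C)\times X$. Then $zv_i$ stays away from the lattice $\Lambda v_i$, so $|Zv_i|\gg1$ uniformly in $\lambda$. Put $h=h_\sigma(t)$ and $Z'=Zh^{1/2}$. The eigenvalues of $h$ are bounded above, so the smallest of them is $\gg D(h)$. Therefore
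\begin{equation}\label{eq:key}
|Z'|^2=\sum_it_i|Zv_i|^2\gg1,\qquad D(h)^{1/2}|Z|\ll|Z'| .
\end{equation}
For $s=hZ^*h_1^{-1}$ we have
\[
D(s)=D(h)^{1/2}\,\overline{D(Z')}\,D(h_1)^{-1},\qquad\la s,Z\ra=\Tr(Z'^*h_1^{-1}Z').
\]
As $D^k$ divides $P$, the integrand has the form $D(h)^{k/2}\,\Phi(Z',h_1)\,\Theta$. Here $\Phi$ is smooth for $Z'\neq0$ and homogeneous of degree $-dnk-2N-2a$ in $Z'$. The form $\Theta$ and all its derivatives in $(z,h_1)$ are $O(|Z|^{a+b+N})$. Since $h^{1/2}$ is bounded and $|Z'|\gg1$, all derivatives of $\Phi(Z',h_1)$ in $(z,h_1)$ are $O(|Z'|^{-k})$.

By \eqref{eq:key}, the integrand and its derivatives in $(z,h_1)$ are thus $O(|Z|^{a+b+N-k})$, uniformly in $t$. This is summable because $k>a+b+3N$. Hence $K_{P,\sigma}\in\mathfrak A(U_\sigma)$.

\emph{The cocycle.} Each integrand is closed, and it is smooth on the closed simplex. By Stokes' theorem, $(K_{P,\sigma})_\sigma$ is a cocycle, with the usual signs, in the total \v Cech complex with values in $\mathfrak A$. It depends $G$-equivariantly on $P$. If $\sigma$ is degenerate, then $D(h_\sigma(t))=0$, so $K_{P,\sigma}=0$. The cocycle therefore lies in the analytic counterpart of $\check C_0$. By Lemma~\ref{lem:cover}, that complex computes $\RG(\cA(\C)\smallsetminus0,\cF^{\rm an})$.

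\emph{Its class.} Add to the covering the open set $\cA\smallsetminus0$ itself, and attach to it the identity matrix in place of $vv^*$. The same formula and the same estimates extend the cocycle to the larger covering. Its restriction to the covering by the single set $\cA\smallsetminus0$ is the form \eqref{eq:K}, with $s(Z)=Z^*h_1^{-1}$. By Lemma~\ref{lem:BM} and $(*)$, the map $P\mapsto(K_{P,\sigma})_\sigma$ represents the restriction of \eqref{eq:res} to $W$, up to sign.

It remains to pull back to $x$, use \eqref{eq:mom}, and pass to the algebraic bases. The vector fields in $P_k$ contribute $\prod\Omega_\tau^{-a_\tau-nk}$. The form $dZ$ contributes $\prod\Omega_\tau^{-n^2}$, and $\rho'([x+\lambda])$ contributes $\prod\eta_\tau^{b_\tau}$.
\end{proof}

\subsection{Borel--Serre duality by simplices}

Let $\mathfrak X=\{s\in M_n(\C)^\Sigma\mid\Tr s=1\}$. This complex affine space contains $X$ as an open subset of a real form. The restriction of $\varpi$ to $X$ is a nonzero constant multiple of Lebesgue measure. Put
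\[
y(h_1,h_2)=\frac{h_2h_1^{-1}}{\Tr(h_2h_1^{-1})}\in\mathfrak X,\qquad f(s)=D(dn\cdot s).
\]
The $dn$ eigenvalues of $y(h_1,h_2)$ are nonnegative and sum to $1$. Hence $0\leq f(y)\leq1$, and $f(y)=1$ exactly on the diagonal of $X\times X$.

\begin{lem}\label{lem:decay}
Fix a tuple $\sigma$, and let $h_1$ stay in a compact subset of $X$. For $\gamma\in\Gamma$ and $t\in\Delta^r$, the point $y=y(h_1,\gamma\cdot h_\sigma(t))$ is bounded, its first derivatives in $(h_1,t)$ are $O(|\gamma|^2)$, and $f(y)\ll|\gamma|^{-2}$.
\end{lem}

\begin{proof}
The vectors $\gamma v_i$ are nonzero elements of a fixed lattice, so \eqref{eq:key} holds with $Z=\gamma$. The denominator of $y$ is comparable to $|Z'|^2\gg1$, and its numerator is $O(|Z'|^2)$. This gives the first two assertions. Since $|D(\gamma)|=1$, we also have $f(y)\ll D(h_\sigma(t))\,|Z'|^{-2dn}\ll|\gamma|^{-2}$.
\end{proof}

In particular, only finitely many translates of the simplex $h_\sigma$ meet a given compact subset of $X$. Degenerate simplices do not meet $X$ at all. So if $c$ represents a cycle of $S_r\otimes_\Gamma V$, then
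\[
\tilde c=\sum_{\gamma\in\Gamma}\gamma c
\]
is a $\Gamma$-invariant locally finite cycle in $X$. We define $\BS(c)\in H^{N-1-r}(\Gamma,V)$ as the Poincar\'e dual of its class in the Borel--Moore homology of $Y_\Gamma$. This definition also makes sense over $R$.

\begin{prop}\label{prop:BS}
The map $\BS$ is an isomorphism over $R$.
\end{prop}

\begin{proof}
This is a standard form of Borel--Serre duality, and we include the argument. By \cite[Theorem~11.4.2]{BS}, the source and the target are isomorphic finitely generated $R$-modules. So it suffices to prove surjectivity.

By Koecher's reduction theory \cite{Ko}, $X$ is covered by a $\GL_n(\cO)$-stable polyhedral complex whose vertices are rays $\R_{>0}vv^*$ with $v\in\cO^n$. This complex is locally finite in $X$ and has finitely many orbits of cells. The cells that meet $X$ compute the Borel--Moore homology of $Y_\Gamma$.

An eigenvalue of an element of $\Gamma$ is congruent to $1$ modulo $M$, so it equals $1$ if it is a root of unity. If $\gamma\in\Gamma$ fixes the ray of $vv^*$, then $\gamma v=uv$ for a unit $u$ all of whose absolute values are equal. Hence $\gamma v=v$, and we can label the vertices by vectors equivariantly. An element that stabilizes a cell acts with finite order on the span of its labels, so it fixes each label.

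By the acyclic carrier theorem, there is an equivariant chain map from the cellular chains to $C_\bullet$ which extends the labeling and sends each cell to a combination of tuples of its own labels. By induction on the dimension, the corresponding simplices represent the fundamental class of the cell relative to its boundary. Cells that do not meet $X$ give only degenerate tuples. Every cellular cycle of $Y_\Gamma$ therefore comes from a cycle of $S_\bullet\otimes_\Gamma V$.
\end{proof}

\subsection{Concentration on the diagonal}

The group $\GL_n(\C)^\Sigma$ acts on $\mathfrak X$ by conjugation, and on $\End V_\rho$ through $g\mapsto\rho({}^tg^{-1})$. The map $y$ is equivariant, and $f$ and $\varpi$ are invariant. We regard $\End V_\rho$ as a subalgebra of $\End V$.

\begin{prop}\label{prop:diag}
Let $k>k_0$ be any integer, and let $Q\colon\mathfrak X\to\End V_\rho$ be an equivariant polynomial map. Then $\int_XQf^k\varpi$ is a scalar, and for every cycle $c$
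\[
\Bigl[\int_{\tilde c}y^*(Qf^k\varpi)\Bigr]=\pm\Bigl(\int_XQf^k\varpi\Bigr)\BS(c).
\]
\end{prop}

\begin{proof}
\emph{Step 1: convergence.} Let $\theta$ be an equivariant $\End V_\rho$-valued polynomial form on $\mathfrak X$. Since $|D(\gamma)|=1$, we have $|\gamma^{-1}|\ll|\gamma|^{dn}$. So $\gamma$ acts on $V$ with norm $O(|\gamma|^{dna+b})$. By Lemma~\ref{lem:decay}, the integrand of $\int_{\gamma c}y^*(f^k\theta)$ is $O(|\gamma|^{2N+dna+b-2k})$, locally uniformly in $h_1$. This is summable over $\Gamma$. Hence $\int_{\tilde c}y^*(f^k\theta)$ is a continuous $\Gamma$-invariant form.

Suppose that $d(f^k\theta)$ is also divisible by $f^k$. Apply Stokes' theorem to each simplex. Degenerate faces contribute nothing, because $f$ vanishes on them. The other faces cancel, because $c$ is a cycle. Thus
\begin{equation}\label{eq:stokes}
\int_{\tilde c}y^*d(f^k\theta)=\pm\,d\int_{\tilde c}y^*(f^k\theta)
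\end{equation}
as currents on $Y_\Gamma$. If $\theta$ has degree $N-2$, then also $\int_Xd(f^k\theta)=0$, since $f$ vanishes on the boundary of the convex set $X$.

\emph{Step 2: reduction to $Q=1$.} For $Z\in M_n(\C)^\Sigma$, let $\partial_Z$ be the derivative along the linear vector field $s\mapsto Zs$. This field has divergence $n\Tr Z$. It descends to projective space, and in the chart $\mathfrak X$ it becomes $\xi_Z=Zs-\Tr(Zs)s$. If $P$ is homogeneous of degree $p$, the Lie derivative of the projective form $P\varpi/(\Tr s)^{N+p}$ gives
\[
d\,\iota_{\xi_Z}(P\varpi)=\bigl(\partial_ZP+n\Tr(Z)P-(N+p)\Tr(Zs)P\bigr)\varpi\quad\text{on }\mathfrak X .
\]
Take $P=f^kP_1$, and note that $\partial_Zf=\Tr(Z)f$. Modulo forms $d(f^k\theta)$, the formula replaces $\Tr(Zs)P_1f^k\varpi$ by $P_2f^k\varpi$ with $\deg P_2=\deg P_1$. The functions $\Tr(Zs)$ are all the linear forms in $s$. By induction on the degree, there are $\kappa\in\End V_\rho$ and a polynomial form $\theta$ with
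\[
(Q-\kappa)f^k\varpi=d(f^k\theta).
\]
Average this identity over $U(n)^\Sigma$. All actions are holomorphic, so $\kappa$ and $\theta$ become equivariant for $\GL_n(\C)^\Sigma$. By Schur's lemma, $\kappa$ is a scalar.

Put $I_k=\int_Xf^k\varpi$, which is nonzero. By Step 1,
\[
\int_XQf^k\varpi=\kappa I_k,\qquad
\Bigl[\int_{\tilde c}y^*(Qf^k\varpi)\Bigr]=\kappa I_k\cdot m_k,\quad\text{where }m_k=\Bigl[I_k^{-1}\int_{\tilde c}y^*(f^k\varpi)\Bigr].
\]
The case $Q=f$ shows that $m_{k+1}=m_k$. It is therefore enough to prove that $m_k\to\pm\BS(c)$.

\emph{Step 3: the limit.} Let $\alpha$ be a compactly supported smooth $V^\vee$-valued $r$-form on $X$. We claim that
\begin{equation}\label{eq:limit}
I_k^{-1}\int_{X\times\tilde c}\alpha(h_1)\wedge y^*(f^k\varpi)\longrightarrow\pm\int_{\tilde c}\alpha\qquad(k\to\infty).
\end{equation}
By the absolute convergence in Step 1 for one fixed exponent, the region $f\leq1/2$ contributes $O(2^{-k})$ to the integral. On the other hand $|I_k|\gg(3/4)^k$, since $f>3/4$ on a nonempty open subset of $X$. So this region is negligible. In the remaining region $h_2$ lies in a compact set, on which $\tilde c$ has finite mass.

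Use coordinates $(h_2,h)$ on $X\times X$, where $g=h_2^{1/2}$ and $h_1$ is the class of $gh^{-1}g$. Then $y=ghg^{-1}$, and
\[
dy=g\bigl(dh+[g^{-1}dg,h]\bigr)g^{-1}.
\]
Thus $f(y)=f(h)$. At the scalar point $h=h_0$ we have $h_1=h_2$, the commutator vanishes, and so $\alpha(h_1)\wedge y^*\varpi=\alpha(h_2)\wedge\varpi(h)$. The probability measures $I_k^{-1}f(h)^k\varpi(h)$ on $X$ converge to the Dirac measure at $h_0$. Hence the integral over $\{h\mid f(h)\geq1/2\}$ converges to $\pm\alpha(h_2)$, uniformly for $h_2$ in compact sets. This proves \eqref{eq:limit}.

The forms representing $m_k$ thus converge, as currents on $Y_\Gamma$, to the current of integration over $\pm\tilde c$. Pairing with closed compactly supported forms gives $m_k\to\pm\BS(c)$.
\end{proof}

\section{Application to the cohomology of congruence subgroups}

We now sum the Hecke translates of the diagonal term and deduce the main results.

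\subsection{The operator-valued $L$-value}

Let $\mathcal M=1+M\cdot M_n(\cO)$. Its elements of unit determinant form the group $\Gamma$. For $t\in1+M\cO$ put
\[
\Psi_k(t)=\psi\bigl((t-1)/M\bigr)\,(t^\Sigma)^{-k-n}.
\]
This function is multiplicative. For admissible $k$ it is trivial on units, so it depends only on the ideal $\mathfrak t=(t)$. Moreover $|\Psi_k(\mathfrak t)|=N_{L/\Q}(\mathfrak t)^{-(k+n)/2}$.

An element $g\in\GL_n(L)$ acts on $V$-valued forms on $X$ by $g_*\phi=g\cdot(g^{-1})^*\phi$. The Hecke operator on $\Gamma$-invariant forms is
\[
T(\mathfrak t)=\sum_{g\in\mathcal M/\Gamma,\ (\det g)=\mathfrak t}g_* .
\]

\begin{thm}\label{thm:formula}
Let $k>k_0$ be admissible. Then $\mathbf L_k=\sum_{\mathfrak t}\Psi_k(\mathfrak t)T(\mathfrak t)$ converges absolutely in $\End H^i(\Gamma,V_\C)$ for every $i$, and $EK_k=\pm\,\mathsf C_k\,\mathbf L_k\circ\BS$, where
\[
\mathsf C_k=M^{N+a+dnk-b}\,(2\pi i)^{dn(n-1)/2}\prod_{\tau\in\Sigma}\Bigl(\frac{\eta_\tau^{b_\tau}}{\Omega_\tau^{a_\tau+nk+n^2}}\prod_{m=1}^n(k+\mu_{\tau,m}+n-m)!\Bigr).
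\]
\end{thm}

\begin{proof}
The definition of $B_k$ gives
\[
B_k(Z/M)=M^{N+a+dnk-b}B_k(Z),\qquad B_k(gZ)=D(g)^{-k-n}\,g_*B_k(Z),
\]
where $g_*$ acts on the variable $h_1$ and on the target $V$. For the second formula, replace $(Z,h_1)$ by $(gZ,g\cdot h_1)$. Then $s$ becomes $sg^{-1}$, the pairing $\la s,Z\ra$ is unchanged, and $\varpi(s)$ is multiplied by $D(g)^{-n}$.

Write $x+\lambda=g\gamma/M$ with $g\in\mathcal M/\Gamma$ and $\gamma\in\Gamma$. By \eqref{eq:chi}, the series in Theorem~\ref{thm:real} equals
\begin{equation}\label{eq:hecke}
M^{N+a+dnk-b}\sum_{\mathfrak t}\Psi_k(\mathfrak t)\,T(\mathfrak t)\,\phi_c,\qquad
\phi_c=\sum_{\gamma\in\Gamma}\gamma_*\int_cB_k(1)=\int_{\tilde c}B_k(1).
\end{equation}
The form $B_k(1)$ is the pullback under $y$ of $\beta_{P_k}(1,s)$. On $\mathfrak X$, the latter is a constant multiple of $\rho({}^ts)f^k\varpi$. By Proposition~\ref{prop:diag} and \eqref{eq:laplace},
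\[
[\phi_c]=\pm J\cdot\BS(c),\qquad J=\int_{\mathcal C}D(h)^k\rho({}^th)\,e^{-\Tr h}\bigwedge_{\tau,l,m}dh_{\tau,lm},
\]
and $J$ is a scalar.

The integral $J$ is a product over $\tau$. In each factor, the exterior product is $\pm(2i)^{n(n-1)/2}$ times Lebesgue measure. Write ${}^th_\tau=u^*u$, with $u$ upper triangular with positive diagonal. The Jacobian is $2^n\prod_mu_{mm}^{2(n-m)+1}$. The matrix coefficient of $\rho_\tau(u^*u)$ at a highest weight vector of length one is $\prod_mu_{mm}^{2\mu_{\tau,m}}$. The resulting Gaussian integrals give
\[
J=\pm(2\pi i)^{dn(n-1)/2}\prod_{\tau}\prod_{m=1}^n(k+\mu_{\tau,m}+n-m)!\,.
\]

In particular $J\neq0$, so by Proposition~\ref{prop:BS} the classes $[\phi_c]$ exhaust the cohomology. The series \eqref{eq:hecke} converges absolutely and locally uniformly. Classes in the finite-dimensional space $H^i(\Gamma,V_\C)$ are detected by finitely many compactly supported forms. Hence $\mathbf L_k$ converges absolutely, and the formula follows from Theorem~\ref{thm:real}.
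\end{proof}

Together with Definition~\ref{def:EK}, this proves Theorem~\ref{A}.

\begin{proof}[Proof of Corollary~\ref{B}]
Fix an admissible $k_1>k_0$. The operator $T(\cO)$ is the identity. So for admissible $k\geq k_1$,
\[
\|\mathbf L_k-1\|\leq2^{-(k-k_1)/2}\sum_{\mathfrak t\neq\cO}|\Psi_{k_1}(\mathfrak t)|\,\|T(\mathfrak t)\| .
\]
Hence $\mathbf L_k$ is invertible in all degrees for large $k$. Then $EK_k\otimes\C$ is an isomorphism, and so is $EK_k\otimes F$.

By Proposition~\ref{prop:BS}, the map $EK_k\circ\BS^{-1}$ is an endomorphism of $H^i(\Gamma,V)$ with the same image as $EK_k$. On the projective $R$-module $H^i(\Gamma,V)/\mathrm{torsion}$ it induces $\pm\mathsf C_k\mathbf L_k$. The Fitting ideal of its cokernel there is generated by its determinant.
\end{proof}

\begin{exmp}
Let $V$ be trivial. On $H^0$, the operator $T(\mathfrak t)$ counts the sublattices of $\cO^n$ of index ideal $\mathfrak t$. So $\mathbf L_k$ is the average of $\prod_{m=0}^{n-1}L_M(\Psi,-m)$ over the Hecke characters $\Psi$ extending $\Psi_k$, where $L_M$ omits the Euler factors at $M$. Up to a power of $M$,
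\[
\mathsf C_k=\prod_{m=0}^{n-1}\prod_{\tau\in\Sigma}\frac{(k+n-m-1)!\,(2\pi i)^m}{\Omega_\tau^{k+n}} .
\]
The $m$-th factor is the usual normalization of the critical value $L_M(\Psi,-m)$. In degree zero, Theorem~\ref{A} is thus consistent with the algebraicity theorem of \cite{KS}.
\end{exmp}

\subsection{Products of Eisenstein classes and the Bianchi case}

In this subsection $\mathsf e^{p,q}$ and $W^{p,q}$ refer to $\Lambda=\cO^n$. For $z_0\in L^n\smallsetminus\cO^n$ and $p-q>dn$, put
\[
\Eis^{p,q}(z_0)=\sum_{z\in z_0+\cO^n}\mathsf e^{p,q}(z).
\]

\begin{lem}\label{lem:untwist}
On a small enough principal congruence subgroup, the class of $\Eis^{p,q}(z_0)$ is a linear combination of Eisenstein--Kronecker classes of $\GL_n$.
\end{lem}

\begin{proof}
Choose an integer $m>1$ with $(m-1)z_0\in\cO^n$. The form $\mathsf e^{p,q}(z)$ is homogeneous of degree $q-p-dn$ under positive scalars. Expand the characteristic function of $m(z_0+\cO^n)\subset z_0+\cO^n$ in the characters $\chi$ of $\cO^n/m\cO^n$. This gives
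\[
(m^{dn+q-p}-1)\,\Eis^{p,q}(z_0)=\sum_{\chi\neq1}\chi(z_0-mz_0)\,\Eis^{p,q}(z_0,\chi).
\]
The factor on the left is nonzero. If $M'\geq3$ is divisible by $m$ and by the order of $z_0$ modulo $\cO^n$, then each $(z_0,\chi,\Gamma(M'^2))$ is a datum of level $M'$. Now apply Proposition~\ref{prop:rankone}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
For fixed $\Gamma'$, the span of the products is defined over $\overline\Q$, so we may work over $\C$. We may also assume that $\Gamma_0=\Gamma(M)$ and that $V$ is as in Section~\ref{ss:coeff}. Choose $k>k_0$ as in Corollary~\ref{B}. The group $H_0(\Gamma,\St\otimes V)$ is spanned by the cycles $c=\sigma\otimes u$, where $\sigma=(v_1,\dots,v_n)$ is a basis of $L^n$. So it suffices to treat $EK_k(c)$ for such a $c$.

Let $g$ be the matrix with columns $v_i$, and put $z_i=Zv_i$ and $s_i=z_i^*h_1^{-1}$. On the simplex $h_\sigma$ we have
\[
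h_\sigma(t)Z^*h_1^{-1}=gs',\qquad\la gs',Z\ra=\sum_it_i\la s_i,z_i\ra,
\]
where $s'$ is the matrix with rows $t_is_i$.

Expand $(P_k(gs')\otimes\rho'(\overline Z))u$ into terms that are homogeneous of degree $p_i$ in the $i$-th row of $s'$ and of degree $q_i$ in $\bar z_i$. Because of the factor $D^k$, we have $p_i\geq dk$. Also $q_i\leq b$, so $p_i-q_i>dn$. By \eqref{eq:laplace}, the integral over the simplex becomes an integral over $t\in\R_{>0}^n$. For each monomial, this integral is a product of $n$ integrals of the form \eqref{eq:laplace}. Therefore
\begin{equation}\label{eq:factor}
\int_cB_k(Z)=\sum_{p,q}\pi_{p,q}\bigl(\mathsf e^{p_1,q_1}(z_1)\wedge\dots\wedge\mathsf e^{p_n,q_n}(z_n)\bigr).
\end{equation}
Up to a constant, $\pi_{p,q}\colon\bigotimes_iW^{p_i,q_i}\to V$ is contraction with the corresponding term of the expansion. It does not depend on $Z$. It is $\Gamma$-equivariant, because the contraction used in Definition~\ref{def:EK} is equivariant for the first factor of $G$, and this factor preserves the degrees $p_i$ and $q_i$.

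Now sum \eqref{eq:factor} over $Z=x+\lambda$ with the weights $\chi(\lambda)$. As a function of $(z_1,\dots,z_n)\in(L^n)^n$, the weight is supported in a lattice and is periodic modulo $(m\cO^n)^n$ for some integer $m\geq1$. It vanishes if some $z_i$ is zero, because $x+\lambda$ is invertible. It is therefore a finite linear combination of products of characteristic functions of cosets of $m\cO^n$, none of which contains $0$.

After rescaling by $m$, Theorem~\ref{thm:real} expresses $EK_k(c)$ as a finite linear combination of the classes of the forms
\[
\pi_{p,q}\bigl(\Eis^{p_1,q_1}(z_{0,1})\wedge\dots\wedge\Eis^{p_n,q_n}(z_{0,n})\bigr),\qquad z_{0,i}\in L^n\smallsetminus\cO^n .
\]
All the factors are invariant under one principal congruence subgroup. Lemma~\ref{lem:untwist} completes the proof.
\end{proof}

Finally, let $L$ be imaginary quadratic and $n=2$. Then $X$ is hyperbolic $3$-space, $\nu=2$, and $\Gamma(M)\subset\mathrm{SL}_2(\cO)$. The classes of Definition~\ref{def:abs} have degree one and come from the square of a CM elliptic curve. A Bianchi cusp form of weight $m+2\geq2$ defines classes in $H^1$ and $H^2$ with coefficients in $\Sym^m\C^2\otimes\overline{\Sym^m\C^2}$. By Corollary~\ref{B}, both classes lie in the complex span of the image of $EK_k$, which is constructed from the fourth power of that curve. By Theorem~\ref{C}, the class in $H^2$ is, on a smaller congruence subgroup, a sum of cup products of two Eisenstein--Kronecker classes.

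\end{document}
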